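\documentclass[10pt,a4paper]{amsart}
\usepackage[left=3.3cm,right=3.3cm,top=4cm,bottom=3.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Gr}{\mathbb G}
\newcommand{\BB}{\mathbf B}
\newcommand{\Hn}{\mathcal H^n}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\BMO}{BMO}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hyp}[thm]{Hypotheses}
\numberwithin{equation}{section}

\begin{document}

\title[Bi-Lipschitz parametrisations of chord-arc surfaces]{BMO $\varepsilon$-regularity and bi-Lipschitz parametrisations of chord-arc surfaces}
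\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask when an $n$-dimensional surface whose tangent plane is small in $\BMO$ has a bi-Lipschitz parametrisation. We show that it does, in any codimension, if its mean curvature with respect to a Legendre-Hadamard elliptic integrand is small in $L^n$. This gives bi-Lipschitz regularity at the critical exponent in Allard's theorem, and shows that graphs of $W^{2,n}$ functions are Lipschitz manifolds, extending two-dimensional theorems of Bi \& Zhou and of Toro to all dimensions. We also show that the curvature assumption can be neither removed nor lowered to $L^p$ with $p<n$. This answers Semmes' question on chord-arc surfaces with small constant in the negative.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We are concerned with $n$-dimensional surfaces $M\subset\R^d$ whose tangent plane $T$ satisfies
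\begin{equation}\label{eq:bmo}
[T]_{\BMO(M)}\le\eps .
\end{equation}
These are the \emph{chord-arc surfaces with small constant} of \textsc{Semmes} \cite{Se1,Se2}. If the oscillation of $T$ is uniformly small then $M$ is a Lipschitz graph, but under \eqref{eq:bmo} the tangent plane may turn through any angle as the scale decreases. Semmes constructed parametrisations with $W^{1,p}$ bounds for large finite $p$, and asked whether bi-Lipschitz ones exist. For curves arclength gives one. As far as we know, the question has remained open for every $n\ge2$.

The classical positive results concern $n=2$ and assume that the curvature is square integrable. \textsc{Toro} \cite{To1} proved that graphs of $W^{2,2}$ functions of two variables have bi-Lipschitz parametrisations, and \textsc{M\"uller \& \v Sver\'ak} \cite{MS1} showed that conformal coordinates provide them; see also \textsc{H\'elein} \cite{He}. More recently \textsc{Bi \& Zhou} \cite{BZ} obtained the same conclusion for integral $2$-varifolds with area ratio close to one and mean curvature small in $L^2$. This is the endpoint $p=n=2$ of the regularity theorem of \textsc{Allard} \cite{Al}, which requires mean curvature in $L^p$ with $p>n$.

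For $n\ge3$ the scale invariant assumption is curvature in $L^n$, and conformal coordinates are not available. The criteria of \textsc{Toro} \cite{To2} and \textsc{David \& Toro} \cite{DT} require the deviation from flatness to be square summable over the scales, which an $L^n$ bound does not give. \textsc{Martino \& Rivi\`ere} \cite{MR} construct good coordinates in even dimensions under the stronger assumption that the second fundamental form is small in $W^{\frac n2-1,2}$. We will show that mean curvature in $L^n$ suffices in every dimension, and that the answer to Semmes' original question is no.

\subsection{Setup and main results}

Throughout $2\le n<d$, and $\Gr$ denotes the set of $n$-planes in $\R^d$, which we identify with their orthogonal projections. Further conventions are collected in Section \ref{sec:notation}.

\begin{defn}\label{def:ca}
Let $W\subset\R^d$ be open and let $M$ be a countably $n$-rectifiable set with $M\cap W$ relatively closed in $W$. Write $\mu$ for the restriction of $\Hn$ to $M$ and $T$ for the approximate tangent plane. We say $M$ is \emph{$\eps$-chord-arc in $W$} if, whenever $x\in M$ and $B_r(x)\subset W$, there is $P\in\Gr$ such that the following hold.
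\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} Each point of $M\cap B_r(x)$ is within $\eps r$ of $x+P$, and each point of $(x+P)\cap B_r(x)$ is within $\eps r$ of $M$.
\item\label{C2} $(1-\eps)\omega_nr^n\le\mu(B_r(x))\le(1+\eps)\omega_nr^n$.
\item\label{C3} $\int_{B_r(x)}|T-P|^2\dd\mu\le\eps^2r^n$.
\end{enumerate}
\end{defn}

Curvature will be measured through the first variation of an energy $\int\Psi(T)\dd\mu$.

\begin{hyp}\label{hyp}
Let $\Psi\colon\Gr\to(0,\infty)$ satisfy the following.
\begin{enumerate}[label=(H\arabic*),start=0]
\item $\Psi$ is of class $C^2$.
\item\label{H1} For $P\in\Gr$ and linear $z\colon P\to P^\perp$ put $F_P(z)=\Psi(\operatorname{graph}z)\sqrt{\det(I+z^tz)}$. Then $F_P''(0)(\xi\otimes\eta):(\xi\otimes\eta)>0$ for all non-zero $\xi\in P^\perp$ and $\eta\in P$.
\end{enumerate}
\end{hyp}

The area integrand $\Psi\equiv1$ is an example. Differentiating the energy along $\mathrm{id}+tX$ gives $\delta_\Psi M(X)=\int B_\Psi(T):\nabla X\dd\mu$ for a continuous map $B_\Psi\colon\Gr\to\R^{d\times d}$. We say $M$ has \emph{$\Psi$-mean curvature} $H$ in $W$ if
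\begin{equation}\label{eq:H}
\delta_\Psi M(X)=-\int H\cdot X\dd\mu\qquad\text{for all }X\in C^1_c(W,\R^d).
\end{equation}
We fix $\kappa=10^{-4}$.

\begin{thm}[Bi-Lipschitz $\eps$-regularity theorem]\label{thm:main}
Let $\Psi$ satisfy Hypotheses \ref{hyp} and let $\delta>0$. There is $\eps=\eps(n,d,\Psi,\delta)>0$ with the following property. If $0\in M$, and $M$ is $\eps$-chord-arc in $B_1$ with $\Psi$-mean curvature satisfying
\[
\norm{H}_{L^n(B_1,\mu)}\le\eps,
\]
then there is a $(1+\delta)$-bi-Lipschitz map $G\colon B_\kappa\to\R^d$ such that $G(0)=0$ and
\[
M\cap B_\kappa=G^{-1}(\R^n).
\]
\end{thm}

By invariance of domain $G(B_\kappa)$ is open. So $G$ maps $M\cap B_\kappa$ onto an open subset of $\R^n$, and it also flattens $M$ in the ambient space. For the area integrand the chord-arc condition follows from a mass bound at a single scale.

\begin{cor}[Allard's theorem at the critical exponent]\label{cor:allard}
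For each $\delta>0$ there is $\eps=\eps(n,d,\delta)>0$ with the following property. Let $V$ be an integral $n$-varifold in $B_1\subset\R^d$ with first variation $-H\norm V$, such that
\[
0\in\spt\norm V,\qquad\norm V(B_1)\le(1+\eps)\omega_n,\qquad\norm H_{L^n(\norm V)}\le\eps .
\]
Then $V$ has multiplicity one in $B_{1/2}$, and the conclusion of Theorem \ref{thm:main} holds for $M=\spt\norm V$ in $B_{\kappa/2}$.
\end{cor}

\begin{cor}[Graphs of $W^{2,n}$ functions]\label{cor:graph}
Let $\Omega\subset\R^n$ be open, $u\in W^{2,n}(\Omega)$ and $\delta>0$. Then every point of the graph of $u$ has a neighbourhood in the graph which is $(1+\delta)$-bi-Lipschitz equivalent to an open subset of $\R^n$.
\end{cor}

Our second theorem answers Semmes' question and shows that the exponent $n$ is sharp.

\begin{thm}[Failure below the critical exponent]\label{thm:counter}
Let $n\ge2$ and $\eps>0$.
\begin{enumerate}[label=(\roman*)]
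\item For every $L\ge1$ there is a smooth hypersurface $M$, diffeomorphic to $\R^n$, equal to $\R^n$ outside $B_2$ and $\eps$-chord-arc in $\R^{n+1}$, such that $M\cap B_3$ has no $L$-bi-Lipschitz embedding into $\R^n$.
\item There is a hypersurface $M\ni0$, smooth away from $0$ and $\eps$-chord-arc in $\R^{n+1}$, such that no neighbourhood of $0$ in $M$ has a bi-Lipschitz embedding into $\R^n$. Its chord-arc constant on balls of radius at most $r$ tends to $0$ with $r$, and its mean curvature lies in $L^p$ for every $1\le p<n$.
\end{enumerate}
\end{thm}

In these examples the oriented unit normal is also small in $\BMO$, as is required in \cite{Se1}.

\subsection{Connection to elliptic systems and earlier constructions}

The analytic step in Theorem \ref{thm:main} is modelled on the work of \textsc{Irving} \cite{Ir}, which develops an idea of \textsc{Moser} \cite{Mo}. Solutions of Legendre-Hadamard systems can be nowhere $C^1$ \cite{MS2}, and by a recent example of \textsc{Guerra \& Tione} \cite{GT} even minimisers in two dimensions can be singular. It is shown in \cite{Ir} that solutions are nevertheless regular where the gradient is small in $\BMO$. The reason is that a Fefferman-Stein inequality bounds the linearisation error by a \emph{small} multiple of the excess, after which ellipticity at one frozen gradient yields a Caccioppoli inequality.

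In Section \ref{sec:decay} we carry this mechanism over to surfaces, in its good-$\lambda$ form (compare \cite[Lemma 6.2]{KT}). It shows that the part of $M$ lying off a graph of small slope has area at most $C\eps E$, where $E$ is the tilt excess, in place of the usual bound $CE$. This gain is what lets us work with \ref{H1} alone. For the area integrand one could use Allard's tilt estimate instead. \textsc{De Rosa \& Tione} \cite{DRT} obtain such an estimate for other integrands under a stronger ellipticity condition.

The resulting decay only shows that a large power of the excess is summable over all locations and scales. In Section \ref{sec:flat} we read this as a critical Sobolev bound in a space of higher dimension, and apply an inequality of \textsc{Bourgain \& Brezis} \cite{BB} to a moving frame. Producing charts from coframes is an idea found in \textsc{Heinonen \& Sullivan} \cite{HS} and \textsc{Heinonen \& Keith} \cite{HK}, where the coframe has bounded exterior derivative.

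Theorem \ref{thm:counter} is proved in Section \ref{sec:counter}, independently of the rest. It uses an observation from \textsc{Bishop}'s construction \cite{Bi} of an $A_1$ weight not comparable to a quasiconformal Jacobian: the length needed to avoid small holes is of higher order than the volume they remove. We combine this with corrugations, and with a stretching argument in the spirit of \textsc{Burago \& Kleiner} \cite{BK} and \textsc{Laakso} \cite{La}.

\subsection{Basic notation}\label{sec:notation}

We regard $\R^n\subset\R^d\subset\R^m$, and write $D_r$, $B_r$, $\BB_r$ for open balls in these three spaces, centred at $0$ unless a centre is given. The volume of $D_1$ is $\omega_n$, the projection onto $\R^n$ is $P_0\in\Gr$, and $P^\perp=I-P$. The mean of $f$ over $A$ is $(f)_A$. A map is $L$-bi-Lipschitz if it changes Euclidean distances by a factor between $L^{-1}$ and $L$. Positive constants $c,C$ depend only on the dimensions and on $\Psi$, unless stated otherwise.

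If $M$ is $\eps$-chord-arc with $\eps\le\frac12$, the \emph{tilt excess} is
\[
E(x,r)=\min_{P\in\Gr}r^{-n}\int_{B_r(x)}|T-P|^2\dd\mu\le\eps^2,
\]
and $P(x,r)$ denotes a minimising plane. It is within $C\eps$ of the plane in Definition \ref{def:ca}, so it satisfies \ref{C1} with $C\eps$ in place of $\eps$. If $x,y\in M$ and $B_s(y)\subset B_r(x)\subset W$, then integrating over $B_s(y)$ gives
\begin{equation}\label{eq:compare}
|P(y,s)-P(x,r)|^2\le C(r/s)^nE(x,r).
\end{equation}

\section{Excess decay for chord-arc surfaces}\label{sec:decay}

\subsection{Approximation by graphs}

The point of the first lemma is the factor $\eps$ in \eqref{eq:bad}.

\begin{lem}[Lipschitz approximation]\label{lem:lip}
Let $M\ni0$ be $\eps$-chord-arc in $B_1$ with $\eps$ sufficiently small. Suppose $P(0,1)=P_0$ and put $E=E(0,1)$. Then there is $u\colon\R^n\to\R^{d-n}$ with $|u|\le C\eps$ and Lipschitz constant at most $C\eps^{1/4}$, whose graph $\Gamma$ satisfies
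\begin{equation}\label{eq:bad}
\Hn\big((M\triangle\Gamma)\cap B_{1/4}\cap P_0^{-1}D_{1/8}\big)\le C\eps E,\qquad\int_{D_{1/8}}|\nabla u|^2\dd x\le CE .
\end{equation}
\end{lem}

\begin{proof}
Put $\lambda=\eps^{1/4}$ and
\[
K=\{y\in M\cap B_{1/4}:|P(y,2^{-k})-P_0|\le2\lambda\text{ for all }k\ge1\},\qquad N=(M\cap B_{1/4})\setminus K .
\]
We first show that $N$ has outer measure
\begin{equation}\label{eq:N}
\mu(N)\le C\eps E .
\end{equation}
For $y\in N$ let $\rho_y\le\frac12$ be the largest dyadic radius with $|P(y,\rho_y)-P_0|>\lambda$, and let $s_y\le\rho_y$ be a dyadic radius with $|P(y,s_y)-P_0|>2\lambda$. By \eqref{eq:compare}, consecutive planes in the sequence $P_0,P(y,\frac12),P(y,\frac14),\dots$ differ by at most $C\eps$. So for small $\eps$ we have $\rho_y\le\frac1{100}$ and $|P(y,\rho_y)-P_0|\le\lambda+C\eps$.

By Vitali's lemma we can select disjoint balls $B_{\rho_i}(y_i)$ from the family $B_{\rho_y}(y)$, so that each ball of the family lies in some $B_{5\rho_i}(y_i)$. On $B_{\rho_i}(y_i)$ the map $T$ is $C\eps$-close in mean square to a plane at distance more than $\lambda$ from $P_0$. Hence
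\begin{equation}\label{eq:stop}
c\lambda^2\sum_i\rho_i^n\le\sum_i\int_{B_{\rho_i}(y_i)}|T-P_0|^2\dd\mu\le E .
\end{equation}
Fix $i$ and put $Q_i=P(y_i,5\rho_i)$, so that $|Q_i-P_0|\le\lambda+C\eps$. Let $N_i$ be the set of $y\in N$ with $B_{\rho_y}(y)\subset B_{5\rho_i}(y_i)$. For such $y$ we have $|P(y,s_y)-Q_i|\ge\lambda/2$, so $c\lambda^2s_y^n\le\int_{B_{s_y}(y)}|T-Q_i|^2\dd\mu$. A second application of Vitali's lemma, together with \ref{C2}, gives
\[
\mu(N_i)\le C\lambda^{-2}\int_{B_{5\rho_i}(y_i)}|T-Q_i|^2\dd\mu\le C\lambda^{-2}\eps^2\rho_i^n .
\]
Summing and using \eqref{eq:stop} we get $\mu(N)\le C\eps^2\lambda^{-4}E$, which is \eqref{eq:N}.

For distinct $y,y'\in K$ choose $k\ge1$ with $2^{-k-1}\le|y-y'|<2^{-k}$. Then \ref{C1} in $B_{2^{-k}}(y)$ gives $|P_0^\perp(y-y')|\le C\lambda|y-y'|$. Also $|P_0^\perp y|\le C\eps$ on $M\cap B_1$. By extension and truncation, $K$ lies on the graph $\Gamma$ of a map $u$ with the stated bounds. The set $M\setminus\Gamma$ is then controlled by \eqref{eq:N}.

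To control $\Gamma\setminus M$, put $s(w)=\dist(w,P_0K)$ for $w\in D_{1/8}$. By \ref{C1}, \ref{C2} and \eqref{eq:N} we have $s(w)\le\frac1{100}$ for small $\eps$. If $s(w)=0$ then $(w,u(w))\in\overline K\subset M$. If $s=s(w)>0$, choose $y\in K$ with $|P_0y-w|<2s$ and a dyadic $\rho\in[4s,8s)$. The plane $y+P(y,\rho)$ contains a point over $w$ within $3s$ of $y$, and by \ref{C1} there is $y'\in M$ within $C\eps s$ of this point. The set $M\cap B_{s/2}(y')$ lies in $B_{1/4}$ and projects into $D_s(w)$, so it is contained in $N$. Its measure is at least $cs^n$. Applying Vitali's lemma to the discs $D_{s(w)}(w)$, we find that $\{s>0\}$ has measure at most $C\mu(N)$. This proves the first estimate in \eqref{eq:bad}.

The second estimate follows from the first, since almost everywhere on $M\cap\Gamma$ the tangent planes agree, and so $|\nabla u|\le C|T-P_0|$ there.
\end{proof}

\subsection{Harmonic approximation and decay}

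Put $h(x,r)=r^{1-n}\int_{B_r(x)}|H|\dd\mu$.

\begin{lem}[Excess decay]\label{lem:decay}
Let $\Psi$ satisfy Hypotheses \ref{hyp}. There are $\theta\in(0,\frac1{16})$ and $\eps_0,C>0$ such that, if $x\in M$ and $M$ is $\eps_0$-chord-arc in $B_r(x)$ with $\Psi$-mean curvature $H$, then
\[
E(x,\theta r)\le\tfrac14E(x,r)+Ch(x,r).
\]
\end{lem}

\begin{proof}
We may take $x=0$ and $r=1$. Suppose the claim fails for a value of $\theta$ to be fixed below. Then there are $\eps_j$-chord-arc sets $M_j$ with $\eps_j\to0$ and
\begin{equation}\label{eq:contra}
E_j(0,\theta)>\tfrac14E_j+jh_j,\qquad\text{where }E_j=E_j(0,1),\quad h_j=h_j(0,1).
\end{equation}
Since $E_j(0,\theta)\le\theta^{-n}E_j$, we have $E_j>0$ and $h_j/E_j\to0$. Rotate coordinates so that $P_j(0,1)=P_0$, and let $F_j$ be the function from \ref{H1} for this plane in the new coordinates. Along a subsequence the rotations converge, so $F_j\to F$ in $C^2$ near $0$. The form $\mathbb A=F''(0)$ satisfies the Legendre-Hadamard condition, with constants depending only on $\Psi$ because $\Gr$ is compact.

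Let $u_j,\Gamma_j$ be given by Lemma \ref{lem:lip} and write $D=D_{1/8}$. For $\varphi\in C^1_c(D,\R^{d-n})$ we test \eqref{eq:H} with $X(x)=\varphi(P_0x)\chi(|P_0^\perp x|)$, where $\chi$ is a cutoff equal to $1$ on $[0,\frac1{16}]$ and to $0$ beyond $\frac18$. We have $\delta_\Psi\Gamma_j(X)=\int_DF_j'(\nabla u_j):\nabla\varphi\dd x$, so \eqref{eq:bad} gives
\[
\Big|\int_DF_j'(\nabla u_j):\nabla\varphi\dd x\Big|\le C(\eps_jE_j+h_j)\norm{\nabla\varphi}_{L^\infty}=o(E_j)\norm{\nabla\varphi}_{L^\infty}.
\]
By mollification this holds for all Lipschitz $\varphi$ of compact support. Since $\nabla u_j\to0$ uniformly, we also have $|F_j'(\nabla u_j)-F_j'(0)-\mathbb A\nabla u_j|\le o(1)|\nabla u_j|$. The maps $v_j=E_j^{-1/2}(u_j-(u_j)_D)$ therefore satisfy $\norm{v_j}_{W^{1,2}(D)}\le C$ and
\begin{equation}\label{eq:almost}
\Big|\int_D\mathbb A\nabla v_j:\nabla\varphi\dd x\Big|\le o(1)\big(\norm{\nabla\varphi}_{L^2}+E_j^{1/2}\norm{\nabla\varphi}_{L^\infty}\big).
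\end{equation}
Along a subsequence $v_j\to v$ weakly in $W^{1,2}(D)$ and strongly in $L^2(D)$, and $\Div\mathbb A\nabla v=0$. By the linear theory \cite[Chapter 10]{Gi}, $v$ is smooth in $D$ and $|\nabla^2v|\le C$ in $D_{1/16}$.

We now run the Caccioppoli argument. Take $\eta\in C_c^\infty(D)$ equal to $1$ on $D_{1/16}$, and put $w_j=v_j-v$ and $\varphi=\eta^2w_j$. The bracket in \eqref{eq:almost} stays bounded, because the $u_j$ are uniformly Lipschitz. Hence $\int\mathbb A\nabla w_j:\nabla(\eta^2w_j)\dd x\to0$. Since $w_j\to0$ in $L^2$, the Legendre-Hadamard condition and Plancherel's theorem give
\[
c\int_D|\nabla(\eta w_j)|^2\dd x\le\int_D\mathbb A\nabla(\eta w_j):\nabla(\eta w_j)\dd x\to0 .
\]
So $\nabla v_j\to\nabla v$ in $L^2(D_{1/16})$. Comparing $T$ with the graph of the linear map $E_j^{1/2}\nabla v(0)$, and using \eqref{eq:bad} once more, we obtain
\[
\limsup_{j\to\infty}\frac{E_j(0,\theta)}{E_j}\le C\theta^{-n}\int_{D_\theta}|\nabla v-\nabla v(0)|^2\dd x\le C\theta^2 .
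\]
Here $C$ does not depend on $\theta$. If $C\theta^2<\frac14$ this contradicts \eqref{eq:contra}.
\end{proof}

\subsection{Summability of the excess}

\begin{lem}\label{lem:sum}
In the setting of Lemma \ref{lem:decay}, let $q>n$ satisfy $\theta^{-n/q}\le2$. If $M$ is $\eps$-chord-arc in $B_1$ with $\eps\le\eps_0$, and $\norm H_{L^n(B_1,\mu)}\le\eta$, then
\[
\int_0^{1/4}\int_{B_{1/2}}E(x,r)^q\dd\mu(x)\frac{\mathrm dr}{r^{n+1}}\le C(q)(\eps^2+\eta)^q .
\]
\end{lem}

\begin{proof}
Put $r_k=\theta^k/4$. Let $e_k$ and $b_k$ be the norms of $E(\cdot,r_k)$ and $h(\cdot,r_k)$ in $L^q(B_{1/2},r_k^{-n}\mu)$. Lemma \ref{lem:decay} gives
\[
e_{k+1}\le\theta^{-n/q}(\tfrac14e_k+Cb_k)\le\tfrac12e_k+Cb_k,
\]
and $e_0\le C\eps^2$. Hence $\sum e_k^q\le C\eps^{2q}+C\sum b_k^q$.

Let $\mathcal MH$ be the centred maximal function of $|H|1_{B_1}$ with respect to $\mu$. By \ref{C2} and H\"older's inequality, $h(x,r)\le C\min\{r\mathcal MH(x),\eta\}$. Splitting the sum at $r_k=\eta/\mathcal MH(x)$ and using $q>n$, we get
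\[
\sum_kr_k^{-n}h(x,r_k)^q\le C\eta^{q-n}\mathcal MH(x)^n .
\]
The maximal theorem in $L^n(\mu)$ now gives $\sum b_k^q\le C\eta^q$. Finally $E(x,r)\le\theta^{-n}E(x,r_k)$ for $r_{k+1}\le r\le r_k$, and the result follows.
\end{proof}

\section{Bi-Lipschitz regularity}\label{sec:flat}

\subsection{Frames and approximate primitives}

We need two scale invariant facts about $W^{1,m}$ maps on $\R^m$, where $m\ge2$. The first is a standard type of lifting result (compare \cite{He}), which we prove by parallel transport.

\begin{lem}[Lifting]\label{lem:lift}
Let $\pi\in W^{1,m}(\BB_2,\Gr)$ satisfy $\norm{\nabla\pi}_{L^m}\le\eps$ with $\eps$ sufficiently small. Then there is $R\in W^{1,m}(\BB_1,O(d))$ with $R\pi R^t=P_0$ and $\norm{\nabla R}_{L^m}\le C\eps$.
\end{lem}

\begin{proof}
Let $\Pi$ be the nearest point projection onto $\Gr$, and let $\phi_t$ be a standard mollifier. By the Poincar\'e inequality $\pi*\phi_t$ is within $C\eps$ of $\Gr$. So $p(z,t)=\Pi(\pi*\phi_t(z))$ is smooth on $\BB_1\times(0,1]$, and
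\begin{equation}\label{eq:p}
|\nabla_zp|+|\partial_tp|\le C\min\{f(z),\eps/t\},
\end{equation}
where $f$ is the maximal function of $|\nabla\pi|1_{\BB_2}$.

For each variable $\alpha\in\{z_1,\dots,z_m,t\}$, the commutator $A_\alpha=[\partial_\alpha p,p]$ is antisymmetric and satisfies $[A_\alpha,p]=\partial_\alpha p$. The image of $p(\cdot,1)$ has diameter at most $C\eps$. Using a local section of $O(d)\to\Gr$ we find a smooth $S(\cdot,1)\colon\BB_1\to O(d)$ with $S^tpS=P_0$ and $|\nabla_zS|\le C\eps$ at $t=1$. Extend $S$ by solving $\partial_tS=A_tS$. Then $S$ remains orthogonal and $S^tpS=P_0$ for all $t$.

For a spatial variable $\alpha$ put $Y=\partial_\alpha S-A_\alpha S$. The second derivatives of $p$ cancel in $\partial_\alpha A_t-\partial_tA_\alpha$, and we get
\[
\partial_tY=A_tY+\big(2[\partial_tp,\partial_\alpha p]+[A_t,A_\alpha]\big)S .
\]
Since $A_t$ is antisymmetric, \eqref{eq:p} gives
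\[
|Y|\le C\eps+C\int_0^1\min\{f,\eps/s\}^2\dd s\le C\eps(1+f).
\]
So $|\nabla_zS|\le C(\eps+f)$, and $\norm{\nabla_zS(\cdot,t)}_{L^m}\le C\eps$ by the maximal theorem. Along a sequence $t\to0$ the maps $S(\cdot,t)$ converge weakly in $W^{1,m}$ and almost everywhere, while $p(\cdot,t)\to\pi$ almost everywhere. We take $R$ to be the transpose of the limit.
\end{proof}

The second fact rests on the following inequality of \textsc{Bourgain \& Brezis} \cite{BB}, of which \textsc{Van Schaftingen} \cite{VS} gave a direct proof. If $f\in L^1(\R^m,\R^m)$ is divergence free and $X\in(W^{1,m}\cap L^\infty)(\R^m,\R^m)$, then
\begin{equation}\label{eq:BB}
\Big|\int_{\R^m}f\cdot X\dd z\Big|\le C(m)\norm f_{L^1}\norm{\nabla X}_{L^m}.
\end{equation}
We use it in its known dual form.

\begin{lem}[Approximate primitives]\label{lem:prim}
For each $R\in(W^{1,m}\cap L^\infty)(\BB_2,\R^{d\times m})$ there is a Lipschitz map $G\colon\BB_1\to\R^d$ with $\norm{\nabla G-R}_{L^\infty(\BB_1)}\le C\norm{\nabla R}_{L^m(\BB_2)}$.
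\end{lem}

\begin{proof}
Let $X$ be a row of $\chi(R-(R)_{\BB_2})$, where $\chi\in C^\infty_c(\BB_2)$ equals $1$ on $\BB_1$. Then $\norm{\nabla X}_{L^m}\le C\norm{\nabla R}_{L^m}$. By \eqref{eq:BB} and the Hahn-Banach theorem there is $Y$ with $\norm Y_{L^\infty}\le C\norm{\nabla X}_{L^m}$ such that $X-Y$ annihilates all divergence free fields in $L^1$. So $X-Y$ is the gradient of a Lipschitz function. We do this for each row and add the linear map $(R)_{\BB_2}$.
\end{proof}

\subsection{A flattening criterion}

No equation is involved in the following result.

\begin{prop}\label{prop:flat}
Let $m\ge d+2$ be an integer and let $\eps$ be sufficiently small depending on $m$. Suppose $M\ni0$ is $\eps$-chord-arc in $B_1$ and
\begin{equation}\label{eq:besov}
\int_0^{1/4}\int_{B_{1/2}}E(x,r)^{m/2}\dd\mu(x)\frac{\mathrm dr}{r^{n+1}}\le\eps^m .
\end{equation}
Then the conclusion of Theorem \ref{thm:main} holds with $\delta=C(m)\eps$.
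\end{prop}

\begin{proof}
Constants in this proof depend on $m$.

\textbf{Step 1: Extending the tangent plane to $\R^m$.} Let $K=M\cap\overline B_{1/4}$ and $\Omega=\BB_{1/50}\setminus K$. Choose a maximal family of points $z_i\in\Omega$ for which the balls $\BB_{\ell_i/20}(z_i)$ are disjoint, where $\ell_i=\dist(z_i,K)<\frac1{50}$. The balls $\BB_{\ell_i/4}(z_i)$ cover $\Omega$, and the balls $\BB^i=\BB_{\ell_i/2}(z_i)$ have bounded overlap. Take a partition of unity $\psi_i$ on $\Omega$ subordinate to the $\BB^i$, with $|\nabla\psi_i|\le C/\ell_i$. Let $x_i\in K$ be a nearest point to $z_i$, and set
\[
\widetilde\pi=\sum_i\psi_iP(x_i,\ell_i).
\]
If $\BB^i$ meets $\BB^j$ then $\ell_i/3\le\ell_j\le3\ell_i$ and $|x_i-x_j|\le6\ell_i$. So $B_{\ell_j}(x_j)\subset B_r(x)$ for every $(x,r)$ in the set $\mathcal R_i=(M\cap B_{\ell_i}(x_i))\times[10\ell_i,12\ell_i]$. By \eqref{eq:compare}, for all such $(x,r)$,
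\[
|\widetilde\pi-P(x,r)|+\ell_i|\nabla\widetilde\pi|\le CE(x,r)^{1/2}\qquad\text{on }\BB^i\cap\Omega .
\]
In particular $\pi=\Pi\circ\widetilde\pi$ is well defined, with $\Pi$ as in Lemma \ref{lem:lift}. The sets $\mathcal R_i$ have bounded overlap, and each has measure at least $c$ for $r^{-n-1}\dd\mu\dd r$. Hence \eqref{eq:besov} gives $\norm{\nabla\pi}_{L^m(\Omega)}\le C\eps$. As $K$ lies in a subspace of codimension at least two, $\pi\in W^{1,m}(\BB_{1/50},\Gr)$.

Suppose $x\in M$ and $\BB_r(x)\subset\BB_{1/50}$. A fixed proportion of the points $z\in\BB_r(x)$ satisfy $\dist(z,\R^d)\ge r/2$. If such a point lies in $\BB^i$, then $\ell_i\ge r/3$ and $B_{\ell_i}(x_i)\subset B_{6r}(x)$. So $|\pi(z)-P(x,r)|\le C\eps$ at these points by \eqref{eq:compare}. With the Poincar\'e inequality this gives
\begin{equation}\label{eq:mean}
\big(|\pi-P(x,r)|\big)_{\BB_r(x)}\le C\eps .
\end{equation}

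\textbf{Step 2: Integrating a frame.} Lemma \ref{lem:lift} gives $R\colon\BB_{1/100}\to O(d)$ with $R\pi R^t=P_0$ and $\norm{\nabla R}_{L^m}\le C\eps$. We pad $R$ with zero columns and apply Lemma \ref{lem:prim}. This gives $G_0\colon\BB_{1/200}\to\R^d$ with $G_0(0)=0$ and $|\nabla G_0-(R,0)|\le C\eps$.

Let $x\in\R^d$ and $\BB=\BB_r(x)\subset\BB_{1/200}$. By the Sobolev-Poincar\'e inequality, $(|R-(R)_\BB|^{2m})_\BB\le(C\eps)^{2m}$. By Chebyshev's inequality there is $z\in\BB$ such that $O=R(z)$ is orthogonal and $|O-(R)_\BB|\le C\eps$. If $x\in M$, then by \eqref{eq:mean} we can also arrange that
\begin{equation}\label{eq:align}
|OP(x,r)O^t-P_0|\le C\eps .
\end{equation}
Morrey's inequality in $W^{1,2m}(\BB)$, applied to $G_0$ minus the linear map $(O,0)$, gives
\begin{equation}\label{eq:affine}
|G_0(y)-G_0(x)-O(y-x)|\le C\eps r\qquad\text{for all }y\in B_r(x).
\end{equation}

Given distinct $x,y\in B_{10\kappa}$ we may take $r=2|x-y|$. So $G_0$ is $(1+C\eps)$-bi-Lipschitz on $B_{10\kappa}$. If moreover $x,y\in M$, then \ref{C1}, \eqref{eq:align} and \eqref{eq:affine} give $|P_0^\perp(G_0(y)-G_0(x))|\le C\eps|x-y|$. Thus $G_0(M\cap B_{10\kappa})$ lies on the graph of a $C\eps$-Lipschitz map $w\colon\R^n\to(\R^n)^\perp$. Put
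\[
G=G_0-w\circ P_0\circ G_0 .
\]
Then $G$ is $(1+C\eps)$-bi-Lipschitz on $B_{10\kappa}$ and also satisfies \eqref{eq:affine}. Moreover $G(0)=0$ and $G(M\cap B_{10\kappa})\subset\R^n$.

\textbf{Step 3: No other points are mapped to $\R^n$.} Let $y\in B_\kappa\setminus M$, let $x\in M$ be a nearest point to $y$, and put $s=|x-y|<\kappa$. By \ref{C1}, the projection of $y$ onto $x+P(x,2s)$ is within $C\eps s$ of $M$. Hence $|P(x,2s)^\perp(y-x)|\ge(1-C\eps)s$. Now \eqref{eq:align} and \eqref{eq:affine} with $r=2s$ give $|P_0^\perp G(y)|\ge(1-C\eps)s>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix an integer $q\ge d$ with $\theta^{-n/q}\le2$, and put $m=2q$. By Lemma \ref{lem:sum} with $\eta=\eps$, the hypotheses of Proposition \ref{prop:flat} hold with $C\eps^{1/2}$ in place of $\eps$. It remains to take $\eps$ small.
\end{proof}

\subsection{Varifolds and graphs}

\begin{proof}[Proof of Corollary \ref{cor:allard}]
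We use the following results from \cite{Al}; see also \cite{Si}.
\begin{enumerate}[label=(\alph*)]
\item Integral varifolds with locally bounded masses and first variations subconverge to an integral varifold.
\item If $\norm H_{L^n}$ is small, then $\norm V(B_r(x))\ge cr^n$ whenever $x\in\spt\norm V$ and $B_r(x)$ lies in the domain of $V$. This is the consequence \cite[8.3]{Al} of the isoperimetric inequality.
\item There is $\delta_0\in(0,1)$ such that a stationary integral varifold in $B_1$, with $0$ in its support and mass at most $(1+\delta_0)\omega_n$, is a smooth graph of multiplicity one in a fixed smaller ball, with bounded curvature.
\end{enumerate}
By (b), in each limit below the supports converge locally in Hausdorff distance.

By (c) there is $\tau\in(0,\frac14)$ such that the varifolds in (c) have mass at most $(1+\delta_0/2)\omega_n\tau^n$ in $\overline B_\tau$. Arguing by contradiction with (a), and using the scale invariance of $\norm H_{L^n}$, we deduce for small $\eps$ that
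\begin{equation}\label{eq:propagate}
\norm V(B_r(x))\le(1+\delta_0)\omega_nr^n\quad\Longrightarrow\quad\norm V(B_{\tau r}(x))\le(1+\delta_0)\omega_n(\tau r)^n
\end{equation}
whenever $x\in\spt\norm V$ and $B_r(x)\subset B_1$.

Now let $V_j$ satisfy the hypotheses with $\eps_j\to0$, and put $M_j=\spt\norm{V_j}$. A subsequence converges to a stationary integral varifold of mass at most $\omega_n$ with $0$ in its support. By the monotonicity formula and (c), this limit is a flat disc of multiplicity one. So for large $j$ the left-hand inequality in \eqref{eq:propagate} holds with $r=\frac14$ at all $x\in M_j\cap B_{1/2}$, and hence with $r=\tau^k/4$ for all $k$. It follows that $V_j$ has multiplicity one in $B_{1/2}$. By (b), $\norm{V_j}$ agrees there with the restriction of $\Hn$ to $M_j$.

We claim that for any $\eps'>0$ the set $M_j$ is $\eps'$-chord-arc in $B_{1/2}$ for large $j$. If not, there are balls $B_{r_j}(x_j)$ on which Definition \ref{def:ca} fails. Rescale these to $B_1$ and pass to a limit. If $r_j$ stays bounded below, the limit is a rescaling of the flat disc. If $r_j\to0$, it is a stationary integral varifold in $\R^d$ whose mass ratios at $0$ are at most $1+\delta_0$ along a sequence of radii tending to infinity. By (c) and scaling it is then a plane of multiplicity one. In both cases the convergence of the varifolds and of their supports gives \ref{C1}--\ref{C3} for large $j$, which is a contradiction.

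So for small $\eps$, Theorem \ref{thm:main} applies in $B_{1/2}$ with $\Psi\equiv1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:graph}]
By smooth approximation, the graph is an integral varifold with mean curvature satisfying $|H|\le C|\nabla^2u|(1+|\nabla u|^2)^{-1/2}$. Hence $H\in L^n(\mu)$.

Assume the given point is the origin, and put $\eta=\norm{\nabla^2u}_{L^n(D_r)}$ and $b=(\nabla u)_{D_r}$. The Sobolev-Poincar\'e and Morrey inequalities give $|u(y)-b\cdot y|\le C\eta r$ on $D_r$. So the part of the graph in $B_r$ lies over a set $S\subset D_r$ on which $|(y,b\cdot y)|\le(1+C\eta)r$. Therefore
\[
\mu(B_r)\le|S|\sqrt{1+|b|^2}+\int_{D_r}|\nabla u-b|\dd y\le\big((1+C\eta)^n+C\eta\big)\omega_nr^n .
\]
Since $\eta\to0$ as $r\to0$, Corollary \ref{cor:allard} applies in $B_r$ for small $r$.
\end{proof}

\section{Chord-arc surfaces without bi-Lipschitz parametrisations}\label{sec:counter}

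We now take $d=n+1$. At each step of the construction we corrugate an active region of the surface, and then remove small holes of relative radius $\rho$ from that region. The holes take up a fraction $\rho^n$ of its area, and this compensates for the area added by the corrugation. The corrugation lengthens curves by a relative amount of order $\rho^n$, whereas in $\R^n$ the holes can be avoided at a cost of order $\rho^{n+1}$.

\subsection{Two length estimates}

\begin{lem}[Avoiding holes]\label{lem:avoid}
Let $0<\rho\le\frac1{12}$, and let $Z\subset\R^n$ be $\lambda$-separated. For every segment $[a,b]$ there is a polygonal path which avoids the balls $\overline D_{\rho\lambda}(z)$, $z\in Z$, stays within $2\lambda$ of $[a,b]$, has endpoints within $2\lambda$ of $a$ and $b$, and has length at most $(1+C\rho^{n+1})|a-b|+C\lambda$.
\end{lem}

\begin{proof}
Take $\lambda=1$, and let $J$ be the segment prolonged by $1$ at both ends. Consider the translates $J+w$, where $w\perp J$ and $|w|<1$. At most $C(|a-b|+1)$ of the balls meet any of these, and each ball meets at most a fraction $\rho^{n-1}$ of them. So some translate meets at most $C\rho^{n-1}(|a-b|+1)$ balls.

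For each such ball $\overline D_\rho(z)$, let $p$ be the point nearest to $z$ on the line containing this translate. Replace the interval of length $\frac12$ centred at $p$ by two segments forming a tent of height $3\rho$. The distance from the tent to $p$ is $3\rho(1+144\rho^2)^{-1/2}>2\rho$, so the tent avoids $\overline D_\rho(z)$. It lies in $\overline D_{1/3}(z)$, so it avoids the other balls and tents. It adds at most $36\rho^2$ to the length. We keep the part of the resulting path lying over $[a,b]$.
\end{proof}

Define $g(y)=\sum_{i=1}^{n+1}2^{-i}\sin y_i$ on $\R^{n+1}$, so that $|g|\le1$ and $|\nabla g|\le1$.

\begin{lem}[Lengthening curves]\label{lem:length}
There is $c_1=c_1(n)>0$ such that for $0<\sigma\le1$, $\lambda>0$ and every Lipschitz curve $\gamma$ in $\R^{n+1}$ from $a$ to $b$,
\[
\int\sqrt{|\gamma'|^2+\sigma^2(\nabla g(\gamma/\lambda)\cdot\gamma')^2}\dd t\ge(1+c_1\sigma^2)(|a-b|-\lambda).
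\]
\end{lem}

\begin{proof}
On any line, $g$ is a sum of sinusoids. Those sharing a non-zero frequency cannot cancel, since each amplitude exceeds the sum of the smaller ones. So $g$ is analytic and non-constant on every line. By periodicity and compactness, its oscillation on every unit segment is at least some $c_0>0$.

Take $\lambda=1$. Using successive exit times from unit balls, we find at least $|a-b|-1$ non-overlapping subarcs of $\gamma$ whose endpoints are at distance $1$. On such an arc the integral is at least $\sqrt{\ell^2+\sigma^2v^2}$, where $\ell\ge1$ is its length and $v$ is the variation of $g$ along it. Fix a small $t_0>0$. If $\ell\ge1+t_0$, this is at least $1+t_0\sigma^2$. Otherwise every point of the chord is within $C\sqrt{t_0}$ of the arc, so $v\ge c_0/2$ if $t_0$ is small enough. In both cases the arc contributes at least $1+c_1\sigma^2$.
\end{proof}

\subsection{The inductive step}

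Fix $L\ge1$ and a small $\tau>0$. By a \emph{pair} $(M,U)$ we mean a smooth properly embedded hypersurface $M$, diffeomorphic to $\R^n$ and equal to $\R^n$ outside a compact subset of $B_2$, together with a non-empty relatively open set $U\subset M$ with $\overline U\subset B_2$. Let $\nu$ be the unit normal, equal to $e_{n+1}$ outside $B_2$. We attach two numbers to a pair.

The first measures flatness. Fix a continuous $\phi\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,1-\tau]$ and to $0$ on $[1,\infty)$. Let $\Delta(M,U)$ be the infimum of those $\Delta$ for which, given any $x\in M$ and $r>0$, there is a unit vector $e$ such that \ref{C1} holds for $P=e^\perp$ with constant $\Delta$, and
\begin{equation}\label{eq:Delta}
\begin{split}
\int_{B_r(x)}(1+\tau1_U)\dd\mu&\le(1+\Delta)\omega_nr^n,\\
\int\phi(|y-x|/r)\,\nu(y)\cdot e\dd\mu(y)&\ge(1-\Delta)\omega_nr^n .
\end{split}
\end{equation}
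These inequalities imply \ref{C2} with constant $\Delta$. Since $|\nu-e|^2\le4(1-\phi\,\nu\cdot e)$, they also give $\int_{B_r(x)}|\nu-e|^2\dd\mu\le8\Delta\omega_nr^n$. Hence for $\Delta\le1$,
\begin{equation}\label{eq:isca}
\Delta(M,U)<\Delta\quad\Longrightarrow\quad M\text{ is }C\sqrt\Delta\text{-chord-arc in }\R^{n+1}.
\end{equation}

The second measures stretching. If $f\colon M\cap B_3\to\R^n$ is an $L$-bi-Lipschitz embedding, then $f(U)$ is open by invariance of domain, and we put
\[
s(f)=\sup\Big\{\frac{|f^{-1}(a)-f^{-1}(b)|}{|a-b|}:[a,b]\subset f(U),\ a\ne b\Big\}\in[L^{-1},L].
\]
Let $I(M,U)$ be the infimum of $s(f)$, with $I(M,U)=\infty$ if there is no such $f$.

\begin{prop}\label{prop:step}
There are $C_0=C_0(n)\ge n$ and $\Lambda=\Lambda(n,L,\tau)>1$ with the following property. For every pair $(M,U)$ there are pairs $(M_\lambda,U_\lambda)$, defined for small $\lambda>0$, such that
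\begin{align}
\limsup_{\lambda\to0}\Delta(M_\lambda,U_\lambda)&\le\max\{\Delta(M,U),C_0\tau\},\label{eq:step1}\\
\liminf_{\lambda\to0}I(M_\lambda,U_\lambda)&\ge\Lambda I(M,U).\label{eq:step2}
\end{align}
\end{prop}

\begin{proof}
Let $\rho=\rho(n,L,\tau)>0$ be small, with $\rho^n\le\tau$ and $4L^2\rho\le\frac1{12}$. Define $\sigma\in(0,\tau]$ by
\begin{equation}\label{eq:sigma}
\sigma^2=\tfrac12\tau\rho^n .
\end{equation}
Choose $\chi_\lambda\in C_c^\infty(U)$ with values in $[0,1]$, such that $\lambda\norm{\nabla\chi_\lambda}_{L^\infty}\to0$ and $\chi_\lambda=1$ on any given compact subset of $U$ once $\lambda$ is small. Put
\[
h_\lambda(x)=\sigma\lambda\chi_\lambda(x)g(x/\lambda),\qquad\Phi_\lambda(x)=x+h_\lambda(x)\nu(x)\qquad(x\in M).
\]
Then $|\Phi_\lambda(x)-x|\le\lambda$, and uniformly for $x\in M$ and unit tangent vectors $v$,
\begin{equation}\label{eq:dPhi}
\nabla\Phi_\lambda(x)v=v+\sigma\chi_\lambda(x)(\nabla g(x/\lambda)\cdot v)\,\nu(x)+o(1)\qquad\text{as }\lambda\to0 .
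\end{equation}
So for small $\lambda$ the map $\Phi_\lambda$ is a smooth $2$-bi-Lipschitz embedding. Indeed, \eqref{eq:dPhi} handles pairs of points closer than a fixed distance depending on $M$, and the displacement bound handles the rest. Let $Z_\lambda$ be a maximal $\lambda$-separated subset of $M$, and define
\[
N_\lambda=M\cap\bigcup_{z\in Z_\lambda}\overline B_{\rho\lambda}(z),\qquad M_\lambda=\Phi_\lambda(M),\qquad U_\lambda=\Phi_\lambda(U\setminus N_\lambda).
\]
For small $\lambda$ this is a pair. We write $\mu_\lambda$ and $\nu_\lambda$ for its area measure and normal.

\textbf{Step 1: Weak limits.} The pull-back of $\nu_\lambda\mu_\lambda$ under $\Phi_\lambda$ is $(\nu-\nabla^Mh_\lambda+o(1))\mu$. The tangential gradient $\nabla^Mh_\lambda$ is bounded and tends weakly to zero. So
\begin{equation}\label{eq:weak1}
\nu_\lambda\mu_\lambda\rightharpoonup\nu\mu .
\end{equation}
The balls $B_\lambda(z)$, $z\in Z_\lambda$, cover $M$ and have measure $(1+o(1))\omega_n\lambda^n$. The holes are disjoint and have measure $(1+o(1))\omega_n\rho^n\lambda^n$. So every weak$^*$ limit of $1_{N_\lambda}$ in $L^\infty(\mu)$ is at least $\rho^n$. The Jacobian of $\Phi_\lambda$ equals $1$ off $U$, and is at most $1+\sigma^2+o(1)$ on $U$. By \eqref{eq:sigma} we have $(1+\sigma^2)(1+\tau-\tau\rho^n)\le1+\tau$. Hence for all non-negative $\zeta\in C_c(\R^{n+1})$,
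\begin{equation}\label{eq:weak2}
\limsup_{\lambda\to0}\int\zeta(1+\tau1_{U_\lambda})\dd\mu_\lambda\le\int\zeta(1+\tau1_U)\dd\mu .
\end{equation}

\textbf{Step 2: Proof of \eqref{eq:step1}.} Let $\Delta>\max\{\Delta(M,U),C_0\tau\}$, and take any $\lambda_j\to0$, $x_j\in M_{\lambda_j}$ and $r_j>0$. It suffices to verify \ref{C1} and \eqref{eq:Delta} with constant $\Delta$ on $B_{r_j}(x_j)$ along a subsequence. There are three cases.

If $r_j\to0$, then by \eqref{eq:dPhi} the surface $M_{\lambda_j}$ eventually agrees in $B_{2r_j}(x_j)$ with a $2\sigma$-Lipschitz graph over a hyperplane through $x_j$. As $\sigma\le\tau$, the conditions hold with a constant $C_0(n)\tau$. This determines $C_0$.

If $r_j\to\infty$ or $|x_j|\to\infty$, the part of $M_{\lambda_j}$ in $B_2$ is negligible, since its area is bounded. The conditions then hold with $e=e_{n+1}$ and constant $n\tau+o(1)$.

Otherwise we may assume $x_j\to x\in M$ and $r_j\to r\in(0,\infty)$. Fix $\Delta'$ with $\Delta(M,U)<\Delta'<\Delta$. For $r'>r$ take a vector $e$ which works for $(M,U)$ on $B_{r'}(x)$ with constant $\Delta'$. If $r'$ is close enough to $r$, then $e$ works on $B_{r_j}(x_j)$ with constant $\Delta$ for large $j$. This follows from the displacement bound, \eqref{eq:weak1}, \eqref{eq:weak2} and the uniform continuity of $\phi$.

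\textbf{Step 3: Proof of \eqref{eq:step2}.} Let $\lambda_j\to0$, and let $f_j\colon M_{\lambda_j}\cap B_3\to\R^n$ be $L$-bi-Lipschitz embeddings with $s(f_j)\to s$. The maps $\widetilde f_j=f_j\circ\Phi_{\lambda_j}$ are $2L$-bi-Lipschitz on $M\cap B_3$. After translating them and passing to a subsequence, they converge uniformly to a map $f$. This map is $L$-bi-Lipschitz, because $\Phi_{\lambda_j}$ tends uniformly to the identity.

Let $[a,b]\subset f(U)$, and choose a relatively open $V\Subset U$ containing $f^{-1}([a,b])$. Choose a convex open neighbourhood $\mathcal O$ of $[a,b]$ at positive distance from $f(\partial V)$. For large $j$ the open set $\widetilde f_j(V)$ meets $\mathcal O$, while its boundary lies in $\widetilde f_j(\partial V)$ and so misses $\mathcal O$. Hence $\mathcal O\subset\widetilde f_j(V)$. Also $\chi_{\lambda_j}=1$ on $V$ for large $j$.

The images under $\widetilde f_j$ of the holes meeting $V$ lie in closed balls of radius $2L\rho\lambda_j$, whose centres are $\lambda_j/(2L)$-separated. We apply Lemma \ref{lem:avoid} with $4L^2\rho$ in place of $\rho$. This gives polygonal paths $\beta_j$ in $\widetilde f_j(V\setminus N_{\lambda_j})\subset f_j(U_{\lambda_j})$, with endpoints tending to $a$ and $b$, such that
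\[
\operatorname{length}(\beta_j)\le(1+C_1\rho^{n+1})|a-b|+o(1),\qquad C_1=C_1(n,L).
\]
The curves $\gamma_j=\widetilde f_j^{-1}\circ\beta_j$ lie in $V$, and their endpoints tend to $f^{-1}(a)$ and $f^{-1}(b)$. By the definition of $s(f_j)$, the curve $\Phi_{\lambda_j}\circ\gamma_j=f_j^{-1}\circ\beta_j$ has length at most $s(f_j)\operatorname{length}(\beta_j)$. By \eqref{eq:dPhi}, its length is at least $1-o(1)$ times the integral in Lemma \ref{lem:length} for $\gamma_j$. In the limit we obtain
\[
(1+c_1\sigma^2)\,|f^{-1}(a)-f^{-1}(b)|\le s\,(1+C_1\rho^{n+1})|a-b| .
\]
So $s\ge\Lambda s(f)\ge\Lambda I(M,U)$, where
\[
\Lambda=\frac{1+\frac12c_1\tau\rho^n}{1+C_1\rho^{n+1}} .
\]
This exceeds $1$ if $\rho$ is small enough, depending only on $n$, $L$ and $\tau$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
(i) The pair $(\R^n,D_1)$ has $\Delta\le n\tau$ and $I\ge L^{-1}$. Choose $k$ with $\Lambda^{k/2}>L^2$. We apply Proposition \ref{prop:step} up to $k$ times, stopping if $I$ becomes infinite. Each time we take $\lambda$ so small that $I$ grows by a factor of at least $\Lambda^{1/2}$, while $\max\{\Delta,C_0\tau\}$ grows by less than $\tau/k$. The final pair has $I>L$, which forces $I=\infty$. So $M\cap B_3$ has no $L$-bi-Lipschitz embedding into $\R^n$. Also $\Delta<(C_0+1)\tau$, so by \eqref{eq:isca} the surface is $\eps$-chord-arc if $\tau$ is small.

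(ii) Let $\eps_j$ decrease to $0$ with $\eps_1$ small, and let $M_j$ be given by (i) with parameters $\eps_j$ and $L=j$. Put $p_j=4^{-j}e_1$. Choose $0<r_j\le\eps_j4^{-j}$ so small that the mean curvature of $p_j+r_jM_j$ satisfies $\int|H|^p\dd\Hn\le2^{-j}$ for $1\le p\le n-1/j$. This is possible because the integral scales like $r_j^{n-p}$. Let $M$ agree with $p_j+r_jM_j$ in each of the disjoint balls $B^j=B_{3r_j}(p_j)$, and with $\R^n$ elsewhere.

Let $x\in M$ and $r>0$. If $B_{2r}(x)$ meets at most one ball $B^j$, then $M$ agrees there with $p_j+r_jM_j$ or with $\R^n$. Otherwise let $j$ be the least index met, so that $4^{-j}\le Cr$. In $B_{2r}(x)$ the surface then lies within $C\eps_jr$ of $\R^n$, and differs from $\R^n$ in a set of measure at most $C\sum_{i\ge j}r_i^n\le C\eps_j^nr^n$. So \ref{C1}--\ref{C3} hold with constant $C\eps_j$. Hence $M$ is $\eps$-chord-arc if $\eps_1$ is small enough. The constants tend to $0$ with $r$, because $j\to\infty$ in the second case and each $M_j$ is smooth.

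By the choice of $r_j$, the mean curvature of $M\setminus\{0\}$ lies in $L^p$ for all $1\le p<n$. The identity \eqref{eq:H} extends across $0$, since cutting off in $B_r$ produces an error of order $r^{n-1}$. Finally, every neighbourhood of $0$ in $M$ contains rescaled copies of $M_j\cap B_3$ for all large $j$. It therefore has no bi-Lipschitz embedding into $\R^n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972), 417--491.

\bibitem{BZ} Y.~Bi and J.~Zhou, \emph{Bi-Lipschitz regularity of 2-varifolds with the critical Allard condition}, arXiv preprint (2022).

\bibitem{Bi} C.~J. Bishop, \emph{An $A_1$ weight not comparable with any quasiconformal Jacobian}, Contemp. Math. \textbf{432} (2007), 7--18.

\bibitem{BB} J.~Bourgain and H.~Brezis, \emph{New estimates for elliptic equations and Hodge type systems}, J. Eur. Math. Soc. \textbf{9} (2007), 277--315.

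\bibitem{BK} D.~Burago and B.~Kleiner, \emph{Separated nets in Euclidean space and Jacobians of biLipschitz maps}, Geom. Funct. Anal. \textbf{8} (1998), 273--282.

\bibitem{DT} G.~David and T.~Toro, \emph{Reifenberg parameterizations for sets with holes}, Mem. Amer. Math. Soc. \textbf{215} (2012).

\bibitem{DRT} A.~De Rosa and R.~Tione, \emph{Regularity for graphs with bounded anisotropic mean curvature}, Invent. Math. \textbf{230} (2022), 463--507.

\bibitem{Gi} E.~Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, 2003.

\bibitem{GT} A.~Guerra and R.~Tione, \emph{A singular minimizer of a smooth strongly polyconvex functional in two dimensions}, arXiv:2609.32404 (2026).

\bibitem{HK} J.~Heinonen and S.~Keith, \emph{Flat forms, bi-Lipschitz parametrizations, and smoothability of manifolds}, Publ. Math. IH\'ES \textbf{113} (2011), 1--37.

\bibitem{HS} J.~Heinonen and D.~Sullivan, \emph{On the locally branched Euclidean metric gauge}, Duke Math. J. \textbf{114} (2002), 15--41.

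\bibitem{He} F.~H\'elein, \emph{Harmonic maps, conservation laws and moving frames}, 2nd ed., Cambridge University Press, 2002.

\bibitem{Ir} C.~Irving, \emph{BMO $\varepsilon$-regularity results for solutions to Legendre-Hadamard elliptic systems}, arXiv preprint (2021).

\bibitem{KT} J.~Kristensen and A.~Taheri, \emph{Partial regularity of strong local minimizers in the multi-dimensional calculus of variations}, Arch. Ration. Mech. Anal. \textbf{170} (2003), 63--89.

\bibitem{La} T.~J. Laakso, \emph{Plane with $A_\infty$-weighted metric not bilipschitz embeddable to $\R^n$}, Bull. London Math. Soc. \textbf{34} (2002), 667--676.

\bibitem{MR} D.~Martino and T.~Rivi\`ere, \emph{Construction of harmonic coordinates for weak immersions}, arXiv preprint (2025).

\bibitem{Mo} R.~Moser, \emph{Vanishing mean oscillation and regularity in the calculus of variations}, preprint, MPI MiS Leipzig (2001).

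\bibitem{MS1} S.~M\"uller and V.~\v Sver\'ak, \emph{On surfaces of finite total curvature}, J. Differential Geom. \textbf{42} (1995), 229--258.

\bibitem{MS2} S.~M\"uller and V.~\v Sver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. \textbf{157} (2003), 715--742.

\bibitem{Se1} S.~Semmes, \emph{Chord-arc surfaces with small constant, I}, Adv. Math. \textbf{85} (1991), 198--223.

\bibitem{Se2} S.~Semmes, \emph{Chord-arc surfaces with small constant, II: good parameterizations}, Adv. Math. \textbf{88} (1991), 170--199.

\bibitem{Si} L.~Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem{To1} T.~Toro, \emph{Surfaces with generalized second fundamental form in $L^2$ are Lipschitz manifolds}, J. Differential Geom. \textbf{39} (1994), 65--101.

\bibitem{To2} T.~Toro, \emph{Geometric conditions and existence of bi-Lipschitz parameterizations}, Duke Math. J. \textbf{77} (1995), 193--227.

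\bibitem{VS} J.~Van Schaftingen, \emph{Estimates for $L^1$-vector fields}, C. R. Math. Acad. Sci. Paris \textbf{339} (2004), 181--186.

\end{thebibliography}

\end{document}
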